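\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sG}{\mathsf G}
\newcommand{\caO}{\mathcal O}
\newcommand{\caD}{\mathcal D}
\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}
\newcommand{\caI}{\mathcal I}
\newcommand{\caH}{\mathcal H}
\newcommand{\caF}{\mathcal F}
\newcommand{\SP}{\mathcal{SP}}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frl}{\mathfrak l}
\newcommand{\frs}{\mathfrak s}
\newcommand{\frr}{\mathfrak r}
\newcommand{\fra}{\mathfrak a}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
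\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Arthur Packets on Special Pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Arthur packets of a real reductive group that consist of special unipotent representations attached to a given nilpotent orbit. Their parameters need not be unipotent, and they correspond to the real forms of the orbits in a special piece. Using the Hilbert scheme of points in the plane, we express the multiplicities in these packets in closed form in terms of the unipotent packets. Their stable characters are a basis for all stable combinations of special unipotent representations for classical groups, and for even orbits of simply connected simple groups with exactly three exceptions. We deduce that multiplicity one fails for Arthur packets of split $F_4$ and $E_8$.
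\end{abstract}

\maketitle

\section{Introduction}

Arthur's conjectures \cite{arthur} attach to a parameter $\psi\colon W_\R\times\SL_2(\C)\to{}^LG$ a packet $\Pi_\psi$ of irreducible representations, and to each $\pi\in\Pi_\psi$ a representation $\tau_\psi(\pi)$ of a component group $A_\psi$. A signed sum $\eta_\psi=\sum\pm\dim\tau_\psi(\pi)\,\pi$ is to be stable. For real groups these objects were constructed in \cite{abv}, and the packets were recently proved unitary in \cite{aimv}. The basic case is that of unipotent parameters. The unipotent packets attached to a nilpotent orbit $\caO^\vee$ of the dual group together make up the set $\Pi(\caO^\vee)$ of special unipotent representations.

Barbasch and Trapa \cite{bt} observed that the stable characters of these packets need not span the stable combinations of members of $\Pi(\caO^\vee)$, and asked what accounts for the rest. When $\caO^\vee$ and its Spaltenstein dual are both even, they constructed a basis indexed by the real forms of the orbits in the special piece of $\caO^\vee$. The additional basis vectors are defined through characteristic cycles. They were not related to Arthur parameters, and for $F_4$ and $E_8$ they were left uncomputed.

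We show that the additional vectors are themselves Arthur's stable characters. The reason is that a parameter which is not unipotent can have a packet made entirely of special unipotent representations. We classify such packets for every group and every orbit (Theorem \ref{t:arthur}). Once they are counted, Arthur's characters suffice far beyond the setting of \cite{bt}.

\begin{theorem}\label{t:intro1}
Suppose that $G$ is of type $A$, symplectic or special orthogonal, or that $G$ is simple and simply connected and $\caO^\vee$ is even. Then the characters $\eta_\psi$ with $\Pi_\psi\subset\Pi(\caO^\vee)$ are a $\Z$-basis for the stable combinations of members of $\Pi(\caO^\vee)$, except when $\caO^\vee$ is $A_4$ in $E_7$ or $E_8$, or is $E_8(a_6)$. In each of these three cases they span a sublattice of corank one.
\end{theorem}

Our second main result, Theorem \ref{t:mult}, computes these packets, again for every group and orbit. It gives $\dim\tau_\psi(\pi)$ as a sum of multiplicities of sign characters in the representations attached to $\pi$ by the unipotent packets. In particular it supplies the characteristic cycle computation missing from \cite{bt}.

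The formula also answers a general question about Arthur packets. The representation $\tau_\psi(\pi)$ is irreducible for tempered packets, and for $p$-adic classical groups this is M\oe glin's multiplicity one theorem \cite{moeglin}. It is not irreducible in general.

\begin{theorem}\label{t:intro2}
For each of the split real groups $F_4$ and $E_8$ there are an Arthur parameter $\psi$ and a special unipotent representation $\pi$ such that $\tau_\psi(\pi)$ is reducible. The Arthur $\SL_2$ is $C_3(a_1)$ and $E_7(a_5)$ respectively.
\end{theorem}

For complex groups a similar phenomenon is implicit in the induction formulas of \cite{bv}. We know of no earlier example for an absolutely simple real group.

Theorem \ref{t:arthur} is an archimedean counterpart of the weak Arthur packet conjecture of \cite{cmo}, studied for $p$-adic groups in \cite{ll}, \cite{go} and \cite{co}. Ciubotaru and Okada \cite{co} show that the orbits in the special piece of an even orbit carry $p$-adic Arthur parameters. Proposition \ref{p:slice}(c) is essentially that fact, for which we include a proof by hand. Our geometric input is the description of slices in special pieces by Fu, Juteau, Levy and Sommers \cite{fjls}. The idea of computing characteristic cycles on the Hilbert scheme from Haiman's work is due to Gordon and Stafford \cite{gs}. Their Kostka numbers for category $\caO$ reappear as one term of our formula. We pass to the slice with Losev's restriction functor \cite{losev2}.

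Section \ref{s:state} contains the statements and two examples. The classification is proved in Sections \ref{s:slice} and \ref{s:basis}, the multiplicity formula in Section \ref{s:mult}, and Theorem \ref{t:intro2} in Section \ref{s:red}.

\section{Statement and Examples of the Main Results}\label{s:state}

Let $G$ be a connected reductive complex group with an inner class of real forms, and let ${}^LG\supset G^\vee$ be its $L$-group. As in \cite{abv} and \cite{bt}, all strong real forms in the inner class are treated together. Fix a nilpotent orbit $\caO^\vee$ for $G^\vee$ and an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\caO^\vee$. Put $\lambda=h/2$. Then $\Pi(\caO^\vee)$ is the set of irreducible representations annihilated by the maximal ideal with infinitesimal character $\lambda$. Write $\Z_\st\Pi(\caO^\vee)$ for the lattice of their stable integral combinations.

Let $\sG$ be the identity component of the centralizer of $\exp(2\pi i\lambda)$ in $G^\vee$. We write $\frg$ for the Lie algebra of $\sG$; that of $G$ will not appear. The orbit $\caO=\sG\cdot e$ is even. If $\caO^\vee$ is even, then $\sG=G^\vee$ and $\caO=\caO^\vee$. The \emph{special piece} $\SP(\caO)$ is the complement in $\ol\caO$ of the closures of the smaller special orbits.

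Let $\frg_j$ be the $j$-eigenspace of $\mathrm{ad}(h)$, put $\frl=\frg_0$, and let $Y$ be the variety of conjugates of the parabolic subalgebra $\bigoplus_{j\ge0}\frg_j$. The moment map $\mu\colon T^*Y\to\ol\caO$ is a resolution of singularities.

Choose representatives $y_i$ for the $\sG$-classes of $y\in{}^LG-G^\vee$ with $y^2=\exp(2\pi i\lambda)$. The involution $\theta_i=\Ad(y_i)$ of $\sG$ has fixed group $K_i$ and gives a decomposition $\frg=\frk_i\oplus\frs_i$. Let $\wt K_i$ be the preimage of $K_i$ in the algebraic universal cover of $G^\vee$. We drop the index $i$ when it is fixed. The following facts are from \cite[Chapters 1, 6, 19, 22, 27]{abv}.

\begin{enumerate}
\item[(A1)] The irreducible representations $\pi$ with infinitesimal character $\lambda$ correspond to the simple $\wt K_i$-equivariant $\caD_Y$-modules $\caM(\pi)$. For a $K_i$-orbit $Q$ on $Y$, let $m_Q(\pi)$ be the multiplicity of $\ol{T_Q^*Y}$ in the characteristic cycle of $\caM(\pi)$. The sums
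\[
\eta_Q=\sum_\pi e(\pi)(-1)^{d(\pi)-\dim Q}\,m_Q(\pi)\,\pi
\]
are a $\Z$-basis for the stable virtual representations. Here $e(\pi)$ is the Kottwitz sign and $d(\pi)$ is the dimension of the support of $\caM(\pi)$.

\item[(A2)] The representation $\pi$ lies in $\Pi(\caO^\vee)$ if and only if the moment image of the characteristic variety of $\caM(\pi)$ meets $\caO$.

\item[(A3)] An Arthur parameter $\psi$ with infinitesimal character $\lambda$ determines, and is determined by, an orbit $Q_\psi$ of some $K_i$. The nilpotent element $e_\psi$ of its $\SL_2$ lies in $\frs_i$, and $K_i\cdot e_\psi$ is dense in $\mu(T^*_{Q_\psi}Y)$. One has $\dim\tau_\psi(\pi)=m_{Q_\psi}(\pi)$ and $\eta_\psi=\eta_{Q_\psi}$. The unipotent parameters attached to $\caO^\vee$ correspond to the $K_i$-orbits on $\caO\cap\frs_i$. For these $Q_\psi$ is closed, and $A_\psi$ is the component group of the centralizer of $e_\psi$ in $\wt K_i$.
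\end{enumerate}

We also use the following fact; see \cite{bb}, \cite{bv0} and \cite[Theorem 8.4]{vogan2}.

\begin{enumerate}
\item[(A4)] The moment image of the characteristic variety of a simple $\wt K$-equivariant $\caD_Y$-module is a union of closures of $K$-orbits lying in a single $\sG$-orbit. This $\sG$-orbit is special.
\end{enumerate}

Let $\Psi(\caO^\vee)$ be the set of conjugacy classes of Arthur parameters with infinitesimal character $\lambda$ and $e_\psi\in\SP(\caO)$.

\begin{theorem}\label{t:arthur}
Let $G$ and $\caO^\vee$ be arbitrary.
\begin{enumerate}
\item[(a)] The map $\psi\mapsto K_i\cdot e_\psi$ is a bijection
\[
\Psi(\caO^\vee)\longrightarrow\coprod_i K_i\bs(\SP(\caO)\cap\frs_i).
\]
For $\psi\in\Psi(\caO^\vee)$, the orbit $Q_\psi$ is the only $K_i$-orbit $Q$ such that $K_i\cdot e_\psi$ is dense in $\mu(T^*_QY)$.
\item[(b)] An Arthur packet $\Pi_\psi$ is contained in $\Pi(\caO^\vee)$ if and only if $\psi\in\Psi(\caO^\vee)$.
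\end{enumerate}
\end{theorem}

By (a), the basis vectors of \cite[Theorem 2.1]{bt} are the $\eta_\psi$, up to sign. The next result contains Theorem \ref{t:intro1}.

\begin{theorem}\label{t:basis}
The $\eta_\psi$ with $\psi\in\Psi(\caO^\vee)$ are a $\Z$-basis of $\Z_\st\Pi(\caO^\vee)$ in each of the following cases.
\begin{enumerate}
\item[(i)] $G$ is of type $A$, symplectic or special orthogonal.
\item[(ii)] $G$ is simple and simply connected, $\caO^\vee$ is even, and $(G,\caO^\vee)$ is not one of $(E_7,A_4)$, $(E_8,A_4)$, $(E_8,E_8(a_6))$.
\item[(iii)] $\caO^\vee$ and its Spaltenstein dual are even.
\end{enumerate}
In the three cases excluded from {\rm(ii)} they span a sublattice of corank one.
\end{theorem}

For other groups and orbits, \eqref{e:corank} gives the corank, but we do not evaluate it.

To state the multiplicity formula we need a local model. Let $\Omega$ be a finite set divided into blocks of sizes $n_1,\dots,n_r\ge2$. Let $H=\prod S_{n_j}$ be the group of permutations preserving each block, and let $\frh$ be its reflection representation. We view $V=\C^2\otimes\frh$ as the space of families $(p_a)_{a\in\Omega}$ of points of the plane that sum to zero on each block. Let $\Hilb\to V/H$ be the product of the Hilbert schemes of $n_j$ points with center of mass zero. For a point $p=(x,y)$ put $\bar p=(x,-y)$.

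Fix $K$ and $e'\in\SP(\caO)\cap\frs$. Choose a triple $(e',h',f')$ with $h'\in\frk$ and $f'\in\frs$, and put
\[
S=(e'+\frg^{f'})\cap\ol\caO,\qquad \wt S=\mu^{-1}(S).
\]

\begin{prop}\label{p:model}
For a suitable $\Omega$ there are identifications $S=V/H$ and $\wt S=\Hilb$, and a permutation $w_0$ of $\Omega$ permuting the blocks, with the following property. Put $\caI=\{w\in w_0H\mid w^2=1\}$. Then $\caI$ is nonempty, and $S\cap\frs$ is the image of the union of the Lagrangian subspaces
\[
L_w=\{(p_a)\in V\mid p_{w(a)}=\bar p_a\text{ for all }a\},\qquad w\in\caI.
\]
\end{prop}

For $v\in\bigcup L_w$, let $H_v$ be its stabilizer, and let $\psi(v)\in\Psi(\caO^\vee)$ be the parameter attached to the $K$-orbit of its image. Every parameter in $\Psi(\caO^\vee)$ is of the form $\psi(0)$ for some $K$ and $e'$. On the open subset $L_w^\reg\subset L_w$ where $H_v=1$, the parameter $\psi(v)$ is a constant unipotent parameter $\psi_w$.

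Let $Z_w$ be the centralizer of $w$ in $H$. By Lemma \ref{l:mono} below, monodromy along $L_w^\reg/Z_w\to K\cdot e_{\psi_w}$ defines a homomorphism $Z_w\to A_{\psi_w}$. The group $Z_w$ is a product of Weyl groups of types $A$ and $B$. Its reflections are
\begin{equation}\label{e:refl}
\begin{gathered}
\text{the transpositions that commute with $w$, and}\\
\text{the products of two disjoint transpositions exchanged by $w$.}
\end{gathered}
\end{equation}
Let $\epsilon_w$ be the character of $Z_w$ equal to $-1$ on all of them.

\begin{theorem}\label{t:mult}
For every $v\in\bigcup L_w$ and every irreducible $\pi$ with infinitesimal character $\lambda$,
\begin{equation}\label{e:mult}
\dim\tau_{\psi(v)}(\pi)=\sum_w\dim\Hom_{Z_w\cap H_v}\bigl(\epsilon_w,\tau_{\psi_w}(\pi)\bigr).
\end{equation}
The sum is over the $H_v$-conjugacy classes of $w\in\caI$ with $v\in L_w$.
\end{theorem}

Write $\eta_\psi(s)$ for the sum obtained from $\eta_\psi$ by replacing $\dim\tau_\psi(\pi)$ with the trace of $s$. It is an endoscopic transfer \cite[Chapter 26]{abv}. Then \eqref{e:mult} is the character identity
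\[
\eta_{\psi(v)}=\sum_w\frac{(-1)^{\dim Q_{\psi(v)}-\dim Q_{\psi_w}}}{|Z_w\cap H_v|}\sum_{s\in Z_w\cap H_v}\epsilon_w(s)\,\eta_{\psi_w}(s).
\]
So whenever Theorem \ref{t:basis} gives a basis, every stable combination is an explicit sum of endoscopic characters of unipotent packets.

\begin{example}
Let $G=\Sp(4)$ and let $\caO^\vee$ have Jordan type $311$. Besides three unipotent parameters, $\Psi(\caO^\vee)$ contains one parameter $\psi$ of Saito--Kurokawa type, with $e_\psi$ of Jordan type $221$. Here $H=S_2=\caI$, so \eqref{e:mult} assembles $\Pi_\psi$ from the $(-1)$-eigenspaces of the transposition in two unipotent packets. Label representations of $\Sp(4,\R)$ by their lowest $\mathrm U(2)$-types. On this group,
\[
\pm\eta_\psi=\pi(1,-1)-\pi(2,2)-\pi(-2,-2).
\]
This differs from the combination printed in \cite[Example 2.2]{bt}. Its stability can be checked directly: it is the unipotent stable character $\pi(0,0)+\pi(1,-1)$ minus a Siegel degenerate principal series.
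\end{example}

\begin{example}
Let $\caO^\vee$ be $F_4(a_3)$ or $E_8(a_7)$, and put $n=4$ or $5$ accordingly. Take $K$ corresponding to the split form and $e'$ in the minimal orbit of the piece. Then $H=S_n$, and $\caI$ consists of the three conjugacy classes of elements of square one.

A symmetric configuration has points on the axis, with multiplicities forming a partition $\kappa$, and pairs of points off the axis, with multiplicities forming a partition $\nu$. There are $9$ pairs $(\kappa,\nu)$ with $|\kappa|+2|\nu|=4$, and $12$ with $|\kappa|+2|\nu|=5$. These are the dimensions found in \cite[Examples 2.3 and 2.4]{bt}.

For $w=1$ one has $A_{\psi_w}=S_n$ (see Section \ref{s:red}). A constituent $[\alpha]$ of $\tau_{\psi_1}(\pi)$ contributes to \eqref{e:mult} at $(\kappa,\emptyset)$ the Kostka number $K_{\alpha^t\kappa}$.
\end{example}

\section{Proof of Proposition \ref{p:model} and Theorem \ref{t:arthur}(a)}\label{s:slice}

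We first ignore the involution. Let $e'$ be any element of $\SP(\caO)$, and define $S$ and $\wt S$ as above. Let $R$ be the centralizer in $\sG$ of the triple $(e',h',f')$, with Lie algebra $\frr$. The Kazhdan action $t\cdot x=t^2\Ad(t^{-h'})x$ contracts $S$ to $e'$. The ring $\C[S]$ is generated in degrees at least $2$, and its part of degree $2$ is a quotient of $\frr$.

\begin{prop}\label{p:slice}
\begin{enumerate}
\item[(a)] There is a Poisson isomorphism $S\simeq V/H$ carrying the Kazhdan action to the action of scalars on $V$.
\item[(b)] It lifts to an isomorphism $\wt S\simeq\Hilb$. In particular $\mu^{-1}(e')$ is irreducible of dimension $\frac12\dim S$.
\item[(c)] One has $\frr=\fra\oplus\frr_0$, where the ideal $\frr_0$ acts trivially on $S$ and the ideal $\fra\simeq\mathfrak{sl}_2^r$ acts through the planes $\C^2$ of the $r$ blocks. If $h''$ is the neutral element of a principal triple in $\fra$, then $h'+h''$ is $\sG$-conjugate to $h$.
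\end{enumerate}
\end{prop}

\begin{proof}
(a) By the Main Theorem of \cite{fjls}, the slice at the minimal orbit of the piece is a product of varieties $(\frh_{n-1}\oplus\frh_{n-1}^*)^k/S_n$, where $\frh_{n-1}$ is the reflection representation of $S_n$. A factor with $k>1$ would produce a transversal singularity $\C^{2k}/\pm1$, which has no crepant resolution. Since $\mu$ is a crepant resolution, $k=1$ in every factor.

Transversal slices to a symplectic leaf are formally unique. So for any $e'$ in the piece, the completion of $S$ is that of some $V/H$, with $H$ a Young subgroup of the group at the minimal orbit. After an isogeny, the Kazhdan action lifts to the completion of $V$ and commutes with $H$, and we linearize it. The symplectic form has weight $2$, so the weights on each plane have the form $1\pm a$. The quadratic invariants then include functions of degrees $2(1\pm a)$, which forces $a=0$. Passing to $\C^\times$-finite functions gives the isomorphism. A symplectic form of weight $2$ on $V$ is constant, so we may normalize it to be the standard one.

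(b) Both $\wt S$ and $\Hilb$ are projective crepant resolutions of $V/H$, so they agree in codimension one. They have exceptional divisors $E_1,\dots,E_r$. As $V/H$ is $\Q$-factorial, an ample class on $\wt S$ has the form $-\sum a_jE_j$ with all $a_j>0$. Every such class is ample on $\Hilb$, so the resolutions are isomorphic. The central fiber is a product of punctual Hilbert schemes, which are irreducible of dimensions $n_j-1$ by Brian\c con's theorem.

(c) The surjection from $\frr$ to the Lie algebra $\mathfrak{sl}_2^r$ of quadratic invariants gives the decomposition. For semisimple $z\in\frr$, the locus of $x\in S$ with $[h'+z,x]=2x$ is the image of the $1$-eigenspace of $z$ on $V$.

Suppose first that $e'\in\frg_2$. Choose $h'\in\frg_0$ and $f'\in\frg_{-2}$. Then $h-h'\in\frr$, and we write $h-h'=z+z_0$ with $z\in\fra$ and $z_0\in\frr_0$. The set $S\cap\frg_2$ is a transversal slice in $\frg_2$, so it contains a point $x$ of the open orbit. Hence $z$ has eigenvalue $1$ on each plane, and is conjugate to $h''$. The element $z_0$ centralizes $x$, and $h\in[\frg,x]$, so $z_0$ is orthogonal to $h$. It is also orthogonal to $h'$ and to $z$. Thus $(z_0,z_0)=0$. Since $z_0$ is a rational semisimple element, $z_0=0$. This proves the last assertion of (c) for every orbit that meets $\frg_2$.

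If the minimal orbit of the piece meets $\frg_2$, then all its orbits do. Indeed, at the minimal orbit the image of the $1$-eigenspace of $h''$ meets every leaf of $S$. It remains to treat the minimal orbit, for $\frg$ simple.

In classical types its partition comes from that of $\caO$ by replacing certain disjoint pairs of parts $(a+1,a-1)$ with $(a,a)$; see \cite{kp} or \cite[\S1.3]{jlsy}. Write the sum of the corresponding two $\mathfrak{sl}_2$-modules as $\C^a\otimes\C^2$. Let $e'$ act there through the first factor, and as $e$ elsewhere. Then $e'\in\frg_2$.

In exceptional types, the even orbits with a nontrivial piece are $E_8(b_6)$, $E_8(a_5)$ and those in the following table \cite{lusztig2}. The last column gives a subalgebra of maximal rank in a Levi subalgebra in which $e$ is regular \cite{sommers1}.
\[
\begin{array}{llll}
\frg&\caO&\text{minimal orbit}&\text{subalgebra}\\ \hline
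G_2&G_2(a_1)&A_1&A_2\\
F_4&F_4(a_3)&A_2+\wt A_1&A_2+\wt A_2\\
E_6,E_7,E_8&A_2&3A_1&4A_1\subset D_4\\
E_6,E_7,E_8&D_4(a_1)&2A_2+A_1&3A_2\\
E_6,E_7,E_8&E_6(a_3)&A_5&A_5+A_1\subset E_6\\
E_7&E_7(a_5)&A_5+A_1&A_5+A_2\\
E_7&E_7(a_3)&D_6&D_6+A_1\\
E_8&2A_2&A_2+3A_1&A_2+4A_1\\
E_8&D_4(a_1)+A_2&A_3+A_2+A_1&A_3+A_2+2A_1\\
E_8&E_8(a_7)&A_4+A_3&2A_4\\
E_8&E_8(b_5)&E_6+A_1&E_6+A_2\\
E_8&E_8(a_3)&E_7&E_7+A_1
\end{array}
\]
(In $E_7$ the labels $3A_1$ and $A_5$ denote the singly primed orbits.) In each row, omitting one simple root vector of the subalgebra from $e$ gives an element of the minimal orbit in $\frg_2$. Finally, $E_8(b_6)$ and $E_8(a_5)$ meet $\mathfrak{so}_{16}$ in the partitions $(9,7)$ and $(13,3)$. Their minimal orbits $A_7$ and $D_7$ meet it in $(8,8)$ and $(13,1,1,1)$. These lie in the corresponding $2$-eigenspaces; for $(8,8)$ this holds for both very even orbits.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:model}]
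Now let $e'\in\frs$. The orbit of $e'$ is $\theta$-stable, and therefore so is the special piece containing it. By Proposition \ref{p:slice}(b), the variety $\mu^{-1}(K\cdot e')$ has dimension
\[
\tfrac12\dim\sG e'+\tfrac12\dim S=\dim Y,
\]
and $K$ permutes its components transitively. It lies in $\mu^{-1}(\frs)$, the union of the conormal bundles to the $K$-orbits. Hence
\begin{equation}\label{e:unique}
\text{there is exactly one orbit $Q$ with $K\cdot e'$ dense in $\mu(T^*_QY)$.}
\end{equation}
Apply (A4) to a simple module supported on $\ol Q$. The special orbit in question lies in $\ol\caO$ and has $e'$ in its closure, so it is $\caO$. Thus $e'\in\ol{\caO\cap\frs}$, and by transversality $S\cap\caO\cap\frs\ne\emptyset$.

The map $-\theta$ is an anti-Poisson involution of $S$ commuting with the Kazhdan action. It therefore lifts to a linear anti-symplectic map $\Theta$ of $V$ normalizing $H$. By the previous paragraph we can choose $\Theta$ to fix a vector with trivial stabilizer. Then $\Theta^2\in H$ fixes that vector, so $\Theta^2=1$.

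Conjugation by $\Theta$ preserves the set of transpositions. So $\Theta$ maps the summand of each block to that of a block by a map $g\otimes u$, where $u$ is a bijection of letters and $\det g=-1$. If the block is preserved, then $u^2$ acts on $\frh_{n_j-1}$ by a scalar. This forces $u^2=1$, hence $g^2=1$, and $g$ is $\SL_2$-conjugate to $\mathrm{diag}(1,-1)$. If two blocks are exchanged, we reach the same form by changing coordinates in one of them. Thus we may assume
\begin{equation}\label{e:Theta}
\Theta=\mathrm{diag}(1,-1)\otimes w_0 .
\end{equation}
The fixed points of $-\theta$ on $V/H$ are then the configurations invariant under $p\mapsto\bar p$, with the blocks permuted by $w_0$. For such a configuration the permutation matching $p_a$ with $\bar p_a$ can be chosen of square one.
\end{proof}

Embed $\mathfrak{sl}_2$ diagonally in $\fra$. By \eqref{e:Theta}, the matrix $\mathrm{diag}(1,-1)$ gives an element of $\frk$. We write $T\simeq\C^\times$ for the corresponding torus of $\SL_2$. As $\SL_2$ is simply connected, $T$ maps to $\wt K$. The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ gives a principal neutral element $h''\in\fra\cap\frs$.

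\begin{proof}[Proof of Theorem \ref{t:arthur}{\rm(a)}]
By (A3) and \eqref{e:unique}, only surjectivity remains. Given $e'\in\SP(\caO)\cap\frs$, put $\lambda'=(h'+h'')/2$. It is $\sG$-conjugate to $\lambda$ by Proposition \ref{p:slice}(c), so $y^2=\exp(2\pi i\lambda')$. Define $\psi$ on $\SL_2$ by the triple $(e',h',f')$, and on $W_\R=\C^\times\cup j\C^\times$ by
\[
\psi(z)=(z/|z|)^{h''},\qquad \psi(j)=\exp(-\pi i\lambda')\,y .
\]
Both factors of $\psi(j)$ act by $-1$ on $e'$ and $f'$, so $\psi(j)$ centralizes the triple. It sends $h''$ to $-h''$. Moreover
\[
\psi(j)^2=\exp(-\pi i(\lambda'+\theta\lambda'))\,y^2=\exp(\pi ih'')=\psi(-1).
\]
So $\psi$ is an Arthur parameter. Its Langlands parameter is given by the pair $(y,\lambda')$, and $e_\psi=e'$.
\end{proof}

\section{Proof of Theorems \ref{t:arthur}(b) and \ref{t:basis}}\label{s:basis}

We use Weyl group representations, as in \cite[\S3]{bt}. Let $W$ be the Weyl group of $\sG$. For nilpotent $x$, let $A(x)$ be its component group in the adjoint group, and let $\sigma(x,\rho)$ be the Springer representation attached to $\rho\in\widehat{A(x)}$. We normalize so that $\sigma(0,1)=\sgn$. Write $\sigma^{\sgn}$ for the subspace of $\sigma$ on which $W(\frl)$ acts by the sign character. Let $\caF$ be the family of $\sigma(e,1)$. Lusztig \cite[Theorem 0.2]{lusztig2} proved that
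\begin{equation}\label{e:lusztig}
\sigma(x,1)\in\caF\quad\Longleftrightarrow\quad x\in\SP(\caO).
\end{equation}

Fix $K$. Let $\caH$ be the rational vector space spanned by the conormal cycles of the $K$-orbits on the full flag variety. It is a $W$-module, and the characteristic cycle map from the Grothendieck group of equivariant $\caD$-modules is surjective and $W$-equivariant \cite{tanisaki}. Moment images filter $\caH$. The graded piece belonging to $K\cdot x$ is
\begin{equation}\label{e:rossmann}
\bigoplus_\rho\rho^{A_K(x)}\otimes\sigma(x,\rho),
\end{equation}
where $A_K(x)$ is the component group of the centralizer in $K$ \cite{rossmann}. Pullback identifies the Grothendieck group and the space of cycles for $Y$ with the $\sgn$-subspaces of those for the full flag variety. The $\sgn$-subspace of \eqref{e:rossmann} is the space of $A_K(x)$-invariants in the homology of $\mu^{-1}(x)$ of degree $\dim\caO-\dim\sG x$; see \cite[\S2]{cnt}.

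Call a simple $\caD_Y$-module \emph{small} if its moment image misses $\caO$. The constituents of a Harish-Chandra cell representation lie in the family of the special orbit of the cell \cite{bv1}, \cite{vogan1}. Therefore the cycles of small modules span
\[
\caH_<=\caH^{\sgn}\cap\Bigl(\text{the sum of the $\sigma$-isotypic subspaces, }\sigma\notin\caF\Bigr).
\]
By (A1) and (A2), $\Z_\st\Pi(\caO^\vee)$ is the lattice of integral functionals on the cycles for $Y$ that vanish on $\caH_<$, summed over the $K_i$.

\begin{proof}[Proof of Theorem \ref{t:arthur}{\rm(b)}]
If $e_\psi\in\SP(\caO)$ and $m_{Q_\psi}(\pi)\ne0$, then $\pi\in\Pi(\caO^\vee)$ by (A4) and (A2).

Conversely, suppose that $\psi$ has infinitesimal character $\lambda$ and that $x=e_\psi\notin\SP(\caO)$. The sum of the components of $\mu^{-1}(x)$ of dimension $\frac12(\dim\caO-\dim\sG x)$ is $A(x)$-invariant. So it defines a vector of $\sigma(x,1)^{\sgn}$ in \eqref{e:rossmann}, with nonzero coefficient at $Q_\psi$. Lift it to a $\sigma(x,1)$-isotypic cycle in $\caH^{\sgn}$ supported over $\ol{K\cdot x}$. By \eqref{e:lusztig} the lift lies in $\caH_<$. Hence $m_{Q_\psi}$ is nonzero on some small module, and $\Pi_\psi\not\subset\Pi(\caO^\vee)$.
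\end{proof}

\begin{proof}[Proof of Theorem \ref{t:basis}]
The $\eta_\psi$ are part of the $\Z$-basis in (A1), so it suffices to compare ranks. Case (iii) then follows from the rank formula of \cite[Theorem 2.1]{bt}.

In general the rank of $\Z_\st\Pi(\caO^\vee)$ is the sum of the numbers $\dim\caH^{\sgn}/\caH_<$. By \eqref{e:rossmann}, \eqref{e:lusztig} and Proposition \ref{p:slice}(b), each $K$-orbit in $\SP(\caO)$ contributes exactly $1$. So the corank is
\begin{equation}\label{e:corank}
\sum_i\ \sum_{K_i\cdot x\not\subset\SP(\caO)}\ \sum_{\sigma(x,\rho)\in\caF}\dim\rho^{A_{K_i}(x)}\cdot\dim\sigma(x,\rho)^{\sgn}.
\end{equation}
By \eqref{e:lusztig}, only $\rho\ne1$ occurs here. This settles type $A$, where $A(x)=1$.

\smallskip
\emph{Classical types.} If $G$ is symplectic or special orthogonal, then $\sG$ is the product of the classical groups of the two eigenspaces of $\exp(2\pi i\lambda)$. The involution preserves both, and we may treat each factor separately. If $G$ is simply connected and $\caO^\vee$ is even, then $\sG$ is adjoint. In both situations, after a triality automorphism in type $D_4$, the group $K$ contains the image of one of
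\[
\mathrm S(\mathrm O_p\times\mathrm O_q)\subset\SO_{p+q},\quad \GL_n\subset\Sp_{2n},\quad \Sp_{2p}\times\Sp_{2q}\subset\Sp_{2p+2q},\quad \GL_n\subset\SO_{2n},
\]
with finite index.

In the first two cases, each orthogonal factor $\mathrm O_m$ of the reductive centralizer of $x$ meets the symmetric subgroup in some $\mathrm O_a\times\mathrm O_{m-a}$. So $A_K(x)\to A(x)$ is onto, and \eqref{e:corank} vanishes.

In the last two cases every part of the partition of $x$ has even multiplicity. Then $x$ is special, $A(x)$ equals Lusztig's quotient $\ol A(x)$ \cite[\S5]{sommers2}, and $x$ is regular in a Levi subalgebra $\mathfrak m$. The total cohomology of the Springer fiber of $x$ is therefore induced from the trivial representation of $W(\mathfrak m)$. It contains the sign twist of the left cell representation of the long element of $W(\mathfrak m)$. This twist lies in the family of $x$ and has $|\ol A(x)|$ distinct constituents \cite{lusztig1}.

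Let $\sigma(x',\rho)$ be one of them. We have $x\in\ol{\sG x'}$ because it occurs in the cohomology of the fiber of $x$. We have $x'\in\ol{\sG x}$ because it lies in the family of $x$ \cite{gm}. So these constituents exhaust the $\sigma(x,\rho)$, and all of the latter lie in the family of $x$. Hence $\sigma(x,\rho)\in\caF$ forces $x\in\caO$, and again \eqref{e:corank} vanishes.

\smallskip
\emph{Exceptional types.} Here $\sG$ is adjoint and $\caO$ is even. The orbits $F_4(a_3)$ and $E_8(a_7)$ are covered by (iii). For the others, compare the tables of families and of the Springer correspondence in \cite[Chapter 13]{carter}. The pairs with $\sigma(x,\rho)\in\caF$ and $x\notin\SP(\caO)$ are as follows.
\[
\begin{array}{lllll}
\frg&\caO&x&\sigma(x,\rho)&\frr\\ \hline
F_4&F_4(a_1)&F_4(a_2)&\phi_{2,4}&0\\
E_7&E_6(a_1)&E_7(a_4)&\phi_{15,7}&0\\
E_7&A_4&A_3+A_2&\phi_{84,15}&A_1+T_1\\
E_8&E_8(a_4)&E_8(b_4)&\phi_{50,8}&0\\
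E_8&E_8(a_6)&D_7(a_1)&\phi_{1050,10}&T_1\\
E_8&E_8(a_6)&E_8(b_6)&\phi_{175,12}&0\\
E_8&E_6(a_1)&E_7(a_4)&\phi_{700,16}&A_1\\
E_8&A_4&A_3+A_2&\phi_{972,32}&B_2+T_1
\end{array}
\]
The last column gives the type of the reductive centralizer $R$ of $x$. For $E_8(b_6)$ we have $A(x)=S_3$ and $\dim\rho=2$. In the other rows $A(x)=S_2$ and $\rho$ is the sign character.

By \cite[\S5]{bv}, the space $\sigma^{\sgn}$ has dimension at most one for $\sigma\in\caF$, and it is nonzero for as many $\sigma$ as $\ol A(e)$ has conjugacy classes. In each case above $\SP(\caO)=\caO$, and $\mu^{-1}(e)$ is a point. So $\dim\sigma(x,\rho)^{\sgn}=1$ in every row.

All involutions here are inner. Let $h'$ be the neutral element of $x$, and write $y=s\exp(\pi ih'/2)$. Then the $K_i$-orbits in $\sG x\cap\frs_i$, for all $i$ together, correspond to the $R$-classes of $s\in R$ with $s^2=\exp(\pi ih')$. The group $A_K(x)$ is the component group of the centralizer of $s$ in $R$.

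For $E_8(b_6)$ we have $R=S_3$. The class $s=1$ contributes $0$ to \eqref{e:corank}, and the class of transpositions contributes $1$.

When $A(x)=S_2$, a class contributes exactly when $s\in R^0$ and its $R^0$-class is not stable under $R$. This cannot happen if $\frr$ is $0$ or $A_1$. Nor can it happen for $D_7(a_1)$: that orbit is even, so $s$ is $\pm1$ in $R^0=\C^\times$.

For $A_3+A_2$, use the partition $(5,3,3,1)$ in $D_6\subset E_7$ and the partition $(5,3,3,1^5)$ in $D_8\subset E_8$. The identity component $R^0$ is a quotient of $\Sp_{2m}\times\C^\times$, with $m=1$ and $m=2$ respectively. On the spinor summand of $\frg$, the factor $\Sp_{2m}$ acts by copies of its standard representation, $\C^\times$ has weights $\pm1,\pm3$, and $h'$ has odd eigenvalues. On the remaining summand $-1\in\Sp_{2m}$, $-1\in\C^\times$ and $\exp(\pi ih')$ act trivially. Hence
\[
R^0=(\Sp_{2m}\times\C^\times)/\langle(-1,-1)\rangle,\qquad \exp(\pi ih')=(-1,1).
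\]
An element of the other component inverts $\C^\times$ and centralizes $\Sp_{2m}$. The solutions $s\in R^0$ are the $(g,1)$ with $g^2=-1$ and the $(g,i)$ with $g^2=1$. The former are fixed. The latter are sent to $(-g,i)$, which is $R^0$-conjugate to $(g,i)$ unless $g=\pm1$. So exactly one $R$-class contributes, and it contributes $1$.
\end{proof}

\section{Proof of Theorem \ref{t:mult}}\label{s:mult}

Fix $K$ and $e'$ as in Proposition \ref{p:model}. We turn $\caM(\pi)$ into an $H$-equivariant module over the Weyl algebra of $V$, determine its composition factors, and read off the characteristic cycle as an intersection number. The first lemma controls the composition factors.

\begin{lemma}\label{l:mono}
Every $\wt K$-equivariant local system on $\caO\cap\frs$ pulls back to a constant local system on $L_w^\reg$.
\end{lemma}

\begin{proof}
The complement of $L_w^\reg$ in $L_w$ is the union of the subspaces $p_a=p_b$. Such a subspace is a hyperplane exactly when the transposition $(ab)$ commutes with $w$. Meridians of these hyperplanes generate the fundamental group.

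A general point of the hyperplane has stabilizer $\langle(ab)\rangle$, which acts on $L_w$ as a reflection. Let $e_1$ be its image in $S$, and apply Proposition \ref{p:model} at $e_1$. The slice there is $\C^2/\pm1$, and it meets $\frs$ in the images of the two axes. Near $e_1$, the variety $\ol\caO\cap\frs$ is the product of $K\cdot e_1$ with this pair of curves. So the meridian is freely homotopic in $\caO\cap\frs$ to the image of a circle about the origin in one axis. That loop is traced by the unit circle of the torus $T$ attached to $e_1$. This circle is a closed loop in $\wt K$, so the monodromy is trivial.
\end{proof}

Let $X$ be the product of the isospectral Hilbert schemes, with projections $\varpi\colon X\to\wt S$ and $q\colon X\to V$. Haiman \cite{haiman1}, \cite{haiman2} proved that $X$ is Cohen--Macaulay, so that $\mathcal P=\varpi_*\caO_X$ is a vector bundle. It has endomorphism ring $\C[V]\rtimes H$ and no higher self-extensions. Put $\Phi=Rq_*\varpi^*$.

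Let $\Lambda=\mu^{-1}(S\cap\frs)$. For $v\in L_w$, let $\Lambda_v$ be the component of $\Lambda$ that dominates the image of $L_w\cap V^{H_v}$. If $\caM$ is a $\wt K$-equivariant $\caD_Y$-module with an equivariant good filtration, then transversality and Theorem \ref{t:arthur}(a) give
\begin{equation}\label{e:restrict}
m_{Q_{\psi(v)}}(\caM)=\text{the multiplicity of }(\gr\caM)|_{\wt S}\text{ along }\Lambda_v .
\end{equation}

\begin{lemma}\label{l:int}
Let $\caN$ be a coherent sheaf on $\wt S$ supported on $\Lambda$. Suppose that
\begin{equation}\label{e:class}
[\Phi\caN]=\sum_{w\in\caI/H}\bigl[\mathrm{Ind}_{Z_w}^H(\caO_{L_w}\otimes\beta_w)\bigr]
\end{equation}
in the Grothendieck group of $H$-equivariant coherent sheaves supported on $\bigcup L_w$, for representations $\beta_w$ of $Z_w$. Define $\beta_w$ for all $w\in\caI$ by conjugation. Then the multiplicity of $\caN$ along $\Lambda_v$ is
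\[
\sum_w\dim\Hom_{Z_w\cap H_v}(\sgn,\beta_w),
\]
summed as in Theorem \ref{t:mult}. Here $\sgn$ is the sign character of $H$.
\end{lemma}

\begin{proof}
Let $\ell=\C\cdot(1,1)\subset\C^2$ and $U=v+\ell\otimes\frh$. The affine subspace $U$ is $H_v$-stable and transversal to every $L_w$. So the stated sum is the multiplicity of $\sgn$ in the Euler characteristic at $v$ of $\Phi\caN\otimes^L\caO_U$. We compute this multiplicity on $\wt S$ by the projection formula.

Near the fiber over $v$, both $\wt S$ and $X$ factor according to the clusters of coinciding points of $v$ \cite[\S3.3]{haiman1}. Consider a cluster of $m$ points at $p$. Choose affine coordinates $(\xi,\zeta)$ centered at $p$ with $p+\ell=\{\zeta=0\}$. The functions $\zeta_1,\dots,\zeta_m$ form a regular sequence on the isospectral scheme, since it is Cohen--Macaulay and their zero locus has half its dimension \cite[\S3.3]{haiman1}. Thus $Lq^*\caO_U$ is the quotient of $\caO_X$ by the ideal $J$ that they generate.

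The $\sgn$-component of $\mathcal P$ is the line bundle $\caO(1)$, which is generated by alternating polynomials. Modulo alternating elements of $J$, each of these is a multiple of the Vandermonde determinant $\Delta(\xi)$. So the $\sgn$-component of $\mathcal P/J$ is supported where $\Delta(\xi)$ generates $\caO(1)$. There the ideals have the form
\[
(g(\xi),\ \zeta-\phi(\xi)),\qquad g\text{ monic of degree }m,\quad \phi=\sum_{j<m}\phi_j\xi^j .
\]
Since $\zeta_a=\phi(\xi_a)$, the ideal $J$ is contained in the ideal generated by the $\phi_j$. Replacing the column $(\xi_a^j)$ of the Vandermonde matrix by $(\zeta_a)$ shows that $\phi_j\Delta(\xi)\in J$. Therefore the $\sgn$-component of $\mathcal P/J$ is $\caO(1)$ restricted to $\{\phi=0\}$.

Taking all clusters together, the $\sgn$-component of $\varpi_*Lq^*\caO_U$ is a line bundle on a smooth subvariety $\Sigma$. It consists of the subschemes whose clusters lie on the lines $p+\ell$. It meets the fiber over $v$ in one point $P$, and the number we want is the intersection multiplicity of $\caN$ with $\Sigma$ at $P$.

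For a subscheme near $P$, the cluster near $p$ lies on a curve close to $p+\ell$. The reflection of the curve carrying the matching cluster near $\bar p$ is close to $p+\bar\ell$. As $\bar\ell\ne\ell$, these two curves meet in a single point near $p$. So if the subscheme lies in $\Lambda$, each of its clusters is concentrated at one point. Hence $\Lambda=\Lambda_v$ near $P$. It is the product of $L_w\cap V^{H_v}$ with the loci $\{g=\xi^m\}$ in the Hilbert schemes of the centered clusters. This is smooth and transversal to $\Sigma$. By Serre's formula, the intersection multiplicity is the multiplicity of $\caN$ along $\Lambda_v$.
\end{proof}

We need one standard construction. Suppose two $\hbar$-flat modules over a quantization reduce to vector bundles $N$ and $N_0$ on a smooth Lagrangian, with $N_0$ of rank one. If $a$ lifts a function vanishing on the Lagrangian, then $\hbar^{-1}a$ acts on both. These operators define a flat \emph{relative connection} on $N\otimes N_0^{-1}$. It is unchanged by tensoring with an invertible bimodule, and its composition factors do not depend on the good filtrations chosen.

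Let $\caM_w$ be the $\caD_Y$-module of the constant sheaf on the closed orbit $Q_{\psi_w}$. The connection of $\caM(\pi)$ relative to $\caM_w$ on $K\cdot e_{\psi_w}$ is the equivariant local system defined by $\tau_{\psi_w}(\pi)$; compare \cite[Chapters 24 and 27]{abv}. Some conventions give the dual, which does not affect \eqref{e:mult}.

\begin{proof}[Proof of Theorem \ref{t:mult}]
Let $\caM=\caM(\pi)$ and $\caN=(\gr\caM)|_{\wt S}$.

\smallskip
\emph{Step 1: restriction to the slice.} Losev \cite[\S6.1]{losev2} (see also \cite{ly}) writes the completion at $e'$ of the Rees algebra of $U(\frg)$ as the completed tensor product of a Weyl algebra and a finite $W$-algebra. The decomposition is compatible with $\theta$, with $T$ and with the Kazhdan action. The completion of a Harish-Chandra module is then the tensor product of a Fock module and the annihilator of a Lagrangian subspace of the Weyl algebra.

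The same argument applies to sections of the microlocalized Rees sheaves of $\caD_Y$ and $\caM$ over affine open subsets of the formal neighborhood of $\mu^{-1}(e')$. The Kazhdan action contracts $\wt S$ to this projective fiber, so the resulting sheaves extend to $\wt S$. We obtain a quantization $\mathcal A$ of $\wt S$ and a coherent $\hbar$-flat $\mathcal A$-module $\caM_\dagger$ with reduction $\caN$. Both are equivariant for $T$ and the Kazhdan action. Splitting off the Fock module does not change relative connections. The period of $\mathcal A$ is the restriction of that of $\caD_Y$, which is $\pm\frac12c_1(K_Y)$ \cite[\S4]{bpw}.

\smallskip
\emph{Step 2: the period is half-integral.} Let $e_1$ lie on the codimension two leaf of $S$ belonging to the $j$th block, and let $C_j=\mu^{-1}(e_1)\simeq\mathbb P^1$. The classes $C_j$ are dual to a basis of $\mathrm{Pic}(\wt S)$. The period takes a value $a_j\in\frac12\Z$ on $C_j$, and $a_j\ne0$ because $-K_Y$ is ample.

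Suppose that $a_j\in\Z$. The slice quantization at $e_1$ is then a quantization of $T^*\mathbb P^1$ with nonzero integral period. Its algebra of global sections is a quotient of $U(\mathfrak{sl}_2)$ with a nonzero finite-dimensional module. So the $W$-algebra of $e_1$ has a finite-dimensional module with integral central character. By \cite[Theorem 1.2.2]{losev1}, $\ol{\sG e_1}$ is the associated variety of a primitive ideal with integral central character. Then $e_1$ is special \cite{bv0}, which is false. Hence every $a_j$ lies in $\frac12+\Z$.

\smallskip
\emph{Step 3: passage to the Weyl algebra.} For a line bundle $\mathcal L$ on $\wt S$, the bundle $\mathcal P\otimes\mathcal L$ deforms uniquely to a right $\mathcal A$-module $\mathcal E$. Its endomorphism algebra is a rational Cherednik algebra for $H$ with parameters $c_j\equiv a_j+\frac12\pmod\Z$, and varying $\mathcal L$ shifts the $c_j$ by arbitrary integers \cite{losev3}. (The shift by $\frac12$ is visible in rank one, where the even part of the Weyl algebra is the quantization of period $\frac12$.) By Step 2 we may choose $\mathcal L$ so that all $c_j=0$. The endomorphism algebra is then the completed Rees algebra of $\caD(\frh)\rtimes H$, where we identify $V=T^*\frh$ with $\frh=\{y=0\}$. Under this identification $L_w$ is the conormal bundle of the fixed subspace $\frh^w$.

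In the cohomology of $R\Gamma(\mathcal E\otimes_{\mathcal A}\caM_\dagger)$, take the vectors that are finite for the two torus actions, and set $\hbar=1$. This gives $H$-equivariant $\caD(\frh)$-modules with good filtrations, graded by the action of $T$ that rescales $\frh$. The alternating sum of the classes of their associated graded modules is $[\Phi(\caN\otimes\mathcal L)]$, since $\hbar$-torsion cancels in the Grothendieck group.

The map $q$ is an isomorphism over the locus where $H$ acts freely. So the modules in positive degree have characteristic varieties of dimension less than $\dim\frh$, and they vanish by Bernstein's inequality. We are left with one holonomic module $M$, with characteristic variety in $\bigcup L_w$, such that
\[
[\gr M]=[\Phi(\caN\otimes\mathcal L)].
\]
Over the free locus $\mathcal E$ is an invertible bimodule, so this passage preserves relative connections on $L_w^\reg$.

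\smallskip
\emph{Step 4: composition factors.} Let $\delta_w$ be the direct image of $\caO_{\frh^w}$ to $\frh$. We claim that all composition factors of $M$ over $\caD(\frh)$ have the form $\delta_w$.

Consider first $\caM_w$. Its characteristic variety is smooth, and so is the intersection of that variety with $\wt S$. Thus $(\caM_w)_\dagger$ has a direct summand supported on the single component dominating the image of $L_w$. Let $\caN_w$ be the reduction of this summand, and let $M_w$ be the module it gives in Step 3. The characteristic cycle of $M_w$ is the sum of the conjugates of $L_w$, each with multiplicity one. The conjugates of $\frh^w$ all have the same dimension. So each composition factor of $M_w$ is the direct image of a line bundle with flat connection on one of them. That connection is graded, hence trivial. Therefore \eqref{e:class} holds for $\caN_w\otimes\mathcal L$ with a single term, given by a character $\beta_w^0$ of $Z_w$.

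Now let $N$ be a composition factor of $M$. Its support is some $\frh^w$, and generically $N$ is the direct image of an irreducible connection $\mathcal C$. On a dense open subset of $L_w$, the connection of $N$ relative to $\delta_w$ is the pullback of $\mathcal C$. It is built from subquotients of the connection of $M$ relative to $M_w$. The latter is the pullback of the local system of $\tau_{\psi_w}(\pi)$. It has regular singularities, being trivialized by a finite cover, and it has no monodromy by Lemma \ref{l:mono}. So $\mathcal C$ is trivial and $N=\delta_w$, as claimed.

It follows that \eqref{e:class} holds for $\caN\otimes\mathcal L$. Comparing relative connections $Z_w$-equivariantly gives
\begin{equation}\label{e:beta}
\beta_w=\beta_w^0\otimes\tau_{\psi_w}(\pi).
\end{equation}

\smallskip
\emph{Step 5: the character $\beta_w^0$.} Let $s$ be one of the reflections \eqref{e:refl}, and let $v$ be a general point of $L_w$ fixed by $s$. Then $Z_w\cap H_v=\{1,s\}$. The sheaf $\caN_w$ has multiplicity zero along $\Lambda_v$. So Lemma \ref{l:int}, applied to $\caN_w\otimes\mathcal L$, gives $\beta_w^0(s)\ne\sgn(s)$. These reflections generate $Z_w$, and hence $\beta_w^0=\sgn\cdot\epsilon_w$.

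Finally, apply Lemma \ref{l:int} to $\caN\otimes\mathcal L$, which has the same multiplicities as $\caN$. Together with \eqref{e:restrict} and \eqref{e:beta}, this gives \eqref{e:mult}.
\end{proof}

\section{Proof of Theorem \ref{t:intro2}}\label{s:red}

Let $\caO^\vee$ be $F_4(a_3)$ or $E_8(a_7)$, with $n=4$ or $5$. The members of $\Pi(\caO^\vee)$ are representations of the split form \cite[Examples 2.3 and 2.4]{bt}. Take $K$ corresponding to the split form of $G^\vee$, so that $\frs$ meets every nilpotent orbit, and take $e'$ in the minimal orbit of the piece. Then $H=S_n$ and $1\in\caI$.

The monodromy map $H\to A(e)\simeq S_n$ is injective \cite[\S1.3]{jlsy}, hence bijective. It factors through $A_{\psi_1}$, which embeds in $A(e)$ because $e$ is distinguished. So $A_{\psi_1}=H$.

Every irreducible representation $\alpha$ of $S_n$ occurs in some $\tau_{\psi_1}(\pi)$. To see this, let $I$ be the kernel of the surjection $U(\frg)\to\Gamma(Y,\caD_Y)$. The corresponding $W$-algebra module at $e$ is one-dimensional, and $\ol A(e)=A(e)$. By Losev and Ostrik \cite{lo}, some Harish-Chandra $U(\frg)/I$-bimodule $B$ therefore restricts to $\alpha$ at $e$. The restriction functor respects tensor products \cite[\S6.1]{losev2}. So the localization of $B\otimes_{U(\frg)}\Gamma(Y,\caM_1)$ has relative local system $\alpha$ on $K\cdot e_{\psi_1}$. One of its composition factors gives the required $\pi$.

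Take $\alpha=[2,1^{n-2}]$. Choose $v\in L_1$ with $H_v$ generated by a transposition, and put $\psi=\psi(v)$. Then $e_\psi$ lies in the orbit of codimension two, which is $C_3(a_1)$ or $E_7(a_5)$. A transposition has a $(-1)$-eigenspace of dimension $n-2$ on $\alpha$. The term $w=1$ of \eqref{e:mult} thus gives
\[
\dim\tau_\psi(\pi)\ge n-2 .
\]

The reductive centralizer $R$ of $e_\psi$ has identity component of type $A_1$, and component group $S_2$ or $S_3$ respectively \cite[Chapter 13]{carter}. By the construction in Section \ref{s:slice}, the centralizer of $\psi$ consists of the $\theta$-fixed elements of $R$ that centralize $h''$. Since $\theta$ inverts the torus generated by $h''$, this centralizer meets $R^0$ in a group of order two. So $A_\psi$ is a central extension of a subgroup of $S_2$, respectively $S_3$, by a group of order two.

For $F_4$ the group $A_\psi$ is therefore abelian, whereas $\dim\tau_\psi(\pi)\ge2$. For $E_8$ it has an abelian subgroup of index at most two, so its irreducible representations have dimension at most $2$, whereas $\dim\tau_\psi(\pi)\ge3$. In both cases $\tau_\psi(\pi)$ is reducible. \qed

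\end{document}
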